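\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{$K$-equivalence and complex oriented cohomology theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MU}{\mathit{MU}}
\newcommand{\La}{\Lambda}
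\newcommand{\uL}{\underline{\Lambda}}
\newcommand{\wt}{\widetilde}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sm}{Sm}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Alg}{Alg}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\emptyset}{\varnothing}

\begin{document}

\begin{abstract}
In view of the conjecture that $K$-equivalent varieties have equivalent derived categories, we ask which generalized cohomology theories take the same value on $K$-equivalent varieties. We prove that complex oriented theories do, locally at each prime. In particular $K$-equivalent varieties have isomorphic topological $K$-groups and complex cobordism groups. Conversely, among connective commutative ring spectra of finite type, only the complex orientable ones give an invariant module. The proof shows that the direct image of the constant sheaf, with modular or $p$-adic coefficients, does not depend on the choice of a crepant resolution. We also obtain, locally at each prime, the algebraic correspondence whose existence was conjectured by Wang.
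\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ and $Y'$ be smooth complex projective varieties. They are called $K$-equivalent if they are birational and their canonical divisors have the same pullback to a common resolution. Birational Calabi--Yau manifolds are the basic example. The main theorem of this paper is that the complex cobordism spectra of $Y$ and $Y'$ are then equivalent as modules after localizing at any prime. It follows that $Y$ and $Y'$ have isomorphic topological $K$-groups, cobordism groups and Morava $K$-theories.

The motivation is the conjecture of Bondal--Orlov \cite{BO} and Kawamata \cite{Ka} that $Y$ and $Y'$ have equivalent derived categories of coherent sheaves. Topological $K$-theory is a derived invariant \cite{AT,Bl}, so the conjecture predicts isomorphisms $K^i(Y)\cong K^i(Y')$, torsion included. As far as we know, this prediction was open.

For ordinary cohomology the situation is better understood. Batyrev \cite{Ba} proved that birational Calabi--Yau manifolds have equal Betti numbers, and Kontsevich introduced motivic integration to prove that $K$-equivalent varieties have equal Hodge numbers. The integral cohomology groups were shown to agree by McLean \cite{McL} in the Calabi--Yau case, and recently by Satriano and Sundbo \cite{SS} in general.

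These results do not determine $K$-theory, because the Atiyah--Hirzebruch spectral sequence has differentials and extensions. Nor can one appeal to the stable homotopy type, which is changed by flops. So it is natural to ask exactly which cohomology theories are preserved. We show that the dividing line is the existence of a complex orientation.

The rest of this introduction states the results precisely, outlines the argument, and compares it with earlier work.

\subsection{Main results}
Our first theorem applies to noncompact varieties as well.

\begin{theorem*}
Let $Y$ and $Y'$ be $K$-equivalent smooth projective varieties, or two crepant resolutions of one variety. For every prime $p$ there is an equivalence of $\MU_{(p)}$-modules
\[\MU_{(p)}\wedge Y_+\simeq \MU_{(p)}\wedge Y'_+.\]
Hence $E^i(Y)\cong E^i(Y')$ for all $i$, whenever $E$ is a complex oriented theory which is $p$-local or has finitely generated coefficient groups.
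\end{theorem*}

To state the converse we need a finiteness condition. By a \emph{coefficient ring} at the prime $p$ we mean a connective $\mathbb{E}_\infty$-ring spectrum $\La$ such that $\pi_0\La$ is a local $\Z_p$-algebra and each $\pi_i\La$ is a finitely generated $\Z_p$-module. Examples are the ordinary rings $\Z/p^n$ and $\Z_p$, and the $p$-completions of $ku$, $\MU$, $ko$, $\mathit{tmf}$ and the sphere spectrum. For a space $B$, write $\La^B$ for the $\La$-module of cochains, so that $\pi_{-i}\La^B=\La^i(B)$.

\begin{theorem*}
For a coefficient ring $\La$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\La$ is complex orientable.
\item[(b)] $\La^Y\simeq\La^{Y'}$ as $\La$-modules for all $K$-equivalent smooth projective varieties $Y$, $Y'$.
\item[(c)] $\La^Y\simeq\La^{Y'}$ as $\La$-modules for all birational projective Calabi--Yau manifolds $Y$, $Y'$.
\end{enumerate}
\end{theorem*}

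\begin{remark}
The equivalences we produce are not canonical, they need not respect cup products, and they depend on $p$. We prove nothing about derived categories themselves.
\end{remark}

\subsection{Direct images and cancellation}
Both positive statements come from a theorem about sheaves.

\begin{theorem*}
Let $\pi\colon Y\to X$ and $\pi'\colon Y'\to X$ be crepant resolutions, and let $\La$ be a complex orientable coefficient ring. Then the derived direct images $\pi_*\uL_Y$ and $\pi'_*\uL_{Y'}$ are isomorphic.
\end{theorem*}

For $\La=\F_p$ this says in particular that the decomposition theorem holds modulo $p$ for one crepant resolution if and only if it holds for all of them.

The proof compares multiplicities. Direct images of constant sheaves from smooth varieties lie in a Krull--Schmidt category, and a complex orientation gives them a blow-up formula. By a theorem of Bittner, the multiplicity of each indecomposable sheaf therefore extends to an additive invariant of varieties over $X$. Motivic integration shows that the classes of $Y$ and $Y'$ differ by terms of negative virtual dimension. Such terms only involve sheaves living in negative degrees, and these cannot be summands of $\pi_*\uL_Y$ or $\pi'_*\uL_{Y'}$.

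\begin{remark}
This argument cannot be run in periodic $K$-theory, where the Tate twist is trivial and negative degrees have no meaning. We reach $K$-theory and the other periodic theories through $\MU$. For this we need to compare the cobordism \emph{modules} of $Y$ and $Y'$, and not only their homotopy groups.
\end{remark}

\subsection{Algebraic correspondences}
Wang \cite{Wa} conjectured that the closure of the graph of a $K$-equivalence can be corrected by degenerate cycles to give a canonical isomorphism between the cohomology groups of $Y$ and $Y'$, and even between their motives. The same cancellation argument gives such a correspondence on integral cohomology, one finite set of primes at a time (Theorem \ref{thm:correspondence}). As a consequence, the group measuring the failure of the integral Hodge conjecture is an invariant of $K$-equivalence in every codimension. This falls short of Wang's conjecture: our correspondence is not canonical, we do not find one that works at all primes simultaneously, and we do not control its action on Chow groups.

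\subsection{Motivic measures and geometric extensions}
The use of Bittner's theorem to map the Grothendieck ring of varieties to a split Grothendieck group, and so to detect torsion, goes back to Ekedahl \cite{Ek}; see also Efimov \cite{Ef}. Satriano and Sundbo \cite{SS} combine a measure which records integral cohomology with Kontsevich's theorem, and our argument follows the same plan. For motives with rational coefficients, arguments of this type appear in \cite{IS}.

The Krull--Schmidt property was applied to direct image sheaves by Juteau, Mautner and Williamson \cite{JMW}. Hone and Williamson \cite{HW} used it, with coefficients that include $p$-completed $K$-theory, to find a summand common to the direct images from all resolutions of a variety. For crepant resolutions our theorem identifies the entire direct image, and not only that summand.

\subsection{Contents}
Section \ref{sec:K0} recalls what we need about Grothendieck groups of varieties and proves the cancellation principle. Section \ref{sec:sheaves} applies it to direct image sheaves, and Section \ref{sec:MU} deduces the results on complex oriented theories. In Section \ref{sec:converse} we construct a sequence of Calabi--Yau flops which detects complex orientability. Section \ref{sec:cycles} treats algebraic correspondences. Section \ref{sec:technical} proves a finiteness statement which is used in Section \ref{sec:sheaves}.

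\section{$K$-equivalence and Grothendieck groups}\label{sec:K0}

\subsection{$K$-equivalence over a base}
A variety is a reduced separated scheme of finite type over $\C$. Sheaves and cohomology always refer to the classical topology. Fix a variety $X$, and let $\Sm(X)$ be the class of smooth varieties equipped with a proper morphism to $X$.

\begin{definition}
Connected varieties $Y,Y'\in\Sm(X)$ are \emph{$K$-equivalent over $X$} if there are a smooth variety $W$ and proper birational $X$-morphisms $W\to Y$ and $W\to Y'$ whose Jacobian divisors $K_{W/Y}$ and $K_{W/Y'}$ are equal.
\end{definition}

\begin{example}\label{ex:K}
If $X$ is a point and $Y$, $Y'$ are projective, this is the usual notion, since numerical equivalence of $K_{W/Y}$ and $K_{W/Y'}$ implies their equality by the negativity lemma \cite[3.39]{KM}. Birational smooth projective varieties with trivial canonical bundle are $K$-equivalent, because both Jacobian divisors are the divisor of a nonzero holomorphic top form on $W$, which is unique up to scale. Any two crepant resolutions of $X$ are $K$-equivalent over $X$, because both Jacobian divisors equal the discrepancy divisor of $W\to X$.
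\end{example}

\subsection{The Grothendieck group of varieties}
Let $K_0(\Var_X)$ be the group generated by isomorphism classes of varieties over $X$, with relations $[Z]=[C]+[Z\setminus C]$ for closed $C\subset Z$. Let $\LL$ be the operator $[Z]\mapsto[Z\times\mathbb{A}^1]$, and put $\cM_X=K_0(\Var_X)[\LL^{-1}]$. For $N\in\Z$, let $F^N\subset\cM_X$ be the subgroup generated by the elements $\LL^{-r}[Z]$ with $\dim Z-r\le -N$.

We use the following two theorems.

\begin{theorem}[{\cite[Theorem 5.1]{Bi}}]\label{thm:Bittner}
The group $K_0(\Var_X)$ is generated by the isomorphism classes of varieties $Z\in\Sm(X)$, subject only to the relations $[\emptyset]=0$ and
\[[\wt Z]-[D]=[Z]-[C],\]
where $\wt Z$ is the blow-up of $Z$ along a smooth closed subvariety $C$, and $D$ is the exceptional divisor.
\end{theorem}

\begin{theorem}[Kontsevich]\label{thm:Kontsevich}
If $Y$ and $Y'$ are $K$-equivalent over $X$, then $[Y]-[Y']\in F^N$ for every $N$.
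\end{theorem}

The second theorem is the change of variables formula of motivic integration \cite{DL,Lo}, in its version over a base \cite{dFLNU,CNS}. That formula identifies the image of $[Y]$ in $\varprojlim\cM_X/F^N$ with the integral of $\LL^{-\operatorname{ord}K_{W/Y}}$ over the arc space of $W$, and the same integral computes $[Y']$. We only need the case $N=1$.

\begin{lemma}\label{lem:dimension}
If $Z$ is a variety over $X$, then $[Z]$ is an integer combination of classes $[Z_i]$ with $Z_i\in\Sm(X)$ and $\dim Z_i\le\dim Z$.
\end{lemma}

\begin{proof}
We use induction on $\dim Z$. Cutting $Z$ into pieces, we may assume that it is smooth and connected. By Nagata compactification and resolution of singularities, $Z$ is a dense open subset of some $\overline Z\in\Sm(X)$. Then $[Z]=[\overline Z]-[\overline Z\setminus Z]$, and $\overline Z\setminus Z$ has smaller dimension.
\end{proof}

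\subsection{Cancellation}
Fix a prime $p$.

\begin{definition}\label{def:realization}
A \emph{realization over $X$} consists of
\begin{itemize}
\item a $\Z_p$-linear additive category $\cC$ in which idempotents split and all Hom modules are finitely generated,
\item an autoequivalence $A\mapsto A\tw1$ of $\cC$, with powers $A\tw r$ for $r\in\Z$,
\item additive functors $H^i$, $i\in\Z$, from $\cC$ to abelian groups, such that $H^i(A\tw1)\cong H^{i-2}(A)$, and such that $A=0$ whenever all $H^i(A)$ vanish,
\item an object $M(Z)\in\cC$ for each isomorphism class of $Z\in\Sm(X)$.
\end{itemize}
We require that $M$ take finite disjoint unions to direct sums, and that the following hold for connected $Z$.
\begin{enumerate}
\item[(R1)] $H^i(M(Z))=0$ unless $0\le i\le 2\dim Z$.
\item[(R2)] If $P\to Z$ is the projectivization of a vector bundle of rank $c$, then $M(P)\cong\bigoplus_{r=0}^{c-1}M(Z)\tw r$.
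\item[(R3)] If $\wt Z\to Z$ is the blow-up along a smooth connected closed subvariety $C$ of codimension $c\ge1$, then $M(\wt Z)\cong M(Z)\oplus\bigoplus_{r=1}^{c-1}M(C)\tw r$.
\end{enumerate}
\end{definition}

The endomorphism rings in $\cC$ are finite $\Z_p$-algebras, hence semiperfect, so $\cC$ is a Krull--Schmidt category \cite[Corollary 4.4]{Kr}. Thus its split Grothendieck group $K(\cC)$ is free on the isomorphism classes of indecomposable objects, and $[A]=[A']$ implies $A\cong A'$.

\begin{proposition}\label{prop:cancel}
For any realization over $X$ there is a homomorphism $\chi\colon\cM_X\to K(\cC)$ with
\[\chi(\LL^r[Z])=[M(Z)\tw r]\qquad\text{for } Z\in\Sm(X),\ r\in\Z.\]
Suppose that $A,A'\in\cC$ satisfy $H^i(A)=H^i(A')=0$ for $i<0$, and that $[A]-[A']\in\chi(F^1)$. Then $A\cong A'$.
\end{proposition}

\begin{proof}
In the situation of (R3), the exceptional divisor $D$ is the projectivized normal bundle of $C$. So (R2) and (R3) give
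\[[M(\wt Z)]-[M(D)]=[M(Z)]-[M(C)].\]
The same equation holds trivially for $C=Z$, and it follows for disconnected $Z$ and $C$ by treating one component at a time. By Theorem \ref{thm:Bittner} we get a homomorphism $\chi$ on $K_0(\Var_X)$. Since $[Z\times\PP^1]=[Z]+\LL[Z]$, condition (R2) shows that $\chi$ intertwines $\LL$ with $\tw1$. Hence it extends to $\cM_X$.

Call an object $B$ \emph{negative} if $H^i(B)=0$ for all $i\ge0$. Summands of negative objects are negative. By Lemma \ref{lem:dimension}, the group $\chi(F^1)$ is generated by classes $[M(Z)\tw{-r}]$ with $Z\in\Sm(X)$ and $r>\dim Z$. These objects are negative by (R1), since $H^i(M(Z)\tw{-r})\cong H^{i+2r}(M(Z))$. So $[A]-[A']$ is a combination of negative indecomposables.

On the other hand, all the functors $H^i$ vanish on a negative summand of $A$ or $A'$, so such a summand is zero. Thus no negative indecomposable occurs in $[A]-[A']$, and we conclude that $[A]=[A']$.
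\end{proof}

\begin{corollary}\label{cor:cancel}
If $Y$ and $Y'$ are $K$-equivalent over $X$, then $M(Y)\cong M(Y')$ in every realization over $X$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{thm:Kontsevich}, Proposition \ref{prop:cancel} and (R1).
\end{proof}

\section{Direct image sheaves}\label{sec:sheaves}

\subsection{Coefficient rings}
Let $\La$ be a coefficient ring, and let $k$ be the residue field of $\pi_0\La$. Since $\La$ is connective, there is a map of ring spectra $\La\to k$. If $B$ has the homotopy type of a finite complex, then $\La^B$ is a perfect $\La$-module and
\begin{equation}\label{eq:reduction}
\pi_{-i}(k\otimes_\La\La^B)=H^i(B;k).
\end{equation}
The homotopy groups of a perfect module are finitely generated over $\Z_p$ and vanish in sufficiently negative degrees.

\begin{lemma}\label{lem:Nakayama}
If $P$ is a perfect $\La$-module and $k\otimes_\La P=0$, then $P=0$. The same holds with $\MU_{(p)}$ in place of $\La$ and $k=\F_p$.
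\end{lemma}

\begin{proof}
If $\pi_jP$ is the lowest nonzero homotopy group, then $\pi_j(k\otimes_\La P)=k\otimes_{\pi_0\La}\pi_jP$. This is nonzero by Nakayama's lemma.
\end{proof}

A \emph{complex orientation} of a ring spectrum $E$ is a class in $\wt E^2(\PP^\infty)$ which restricts to $1\in\pi_0E=\wt E^2(\PP^1)$. It determines Thom classes for complex vector bundles and a map of homotopy ring spectra $\MU\to E$. We will also use the following standard fact \cite[Part II, \S2]{Ad}, which holds with or without an orientation: if $e\in\wt E^2(\PP^n)$ restricts to a unit of $\pi_0E$ on $\PP^1$, then
\begin{equation}\label{eq:basis}
1,e,\dots,e^n\ \text{ is a basis of } E^\bullet(\PP^n)\text{ over }E^\bullet(\mathrm{pt}).
\end{equation}
When $E$ is oriented, this applies to the Euler class of $\cO(-1)$.

\subsection{Sheaves of modules}
Let $D(X,\La)$ be the homotopy category of sheaves of $\La$-module spectra on $X$, and let $\uL_X$ be the constant sheaf. For an ordinary ring $\La$ this is the usual derived category of sheaves. All functors are derived. We need only the following properties, for which see \cite[\S\S7.2--7.3]{HTT}, \cite[Appendix A]{HA} and \cite{Vo}.
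\begin{itemize}
\item The sections of the constant sheaf over a locally compact semialgebraic set $B$ are $\La^B$.
\item Direct images under proper maps commute with base change.
\item A map of sheaves is an isomorphism if it is one on every stalk.
\item An open subset and its closed complement give the usual distinguished triangle of extensions by zero.
\end{itemize}

For $f\colon Z\to X$ in $\Sm(X)$, put $M(Z)=f_*\uL_Z$. Let $\cC\subset D(X,\La)$ be the full subcategory of direct summands of finite sums of shifts of these objects. Idempotents split in $\cC$, since they split in any triangulated category with countable coproducts \cite[3.2]{BN}. The next result is proved in Section \ref{sec:technical}.

\begin{proposition}\label{prop:finite}
For $A,B\in\cC$, the $\Z_p$-module $\Hom(A,B)$ is finitely generated.
\end{proposition}

The stalk of $M(Z)$ at $x$ is $\La^{f^{-1}(x)}$, so every object of $\cC$ has perfect stalks. Define
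\[A\tw1=A[-2],\qquad H^i(A)=\prod_{x\in X}\pi_{-i}(k\otimes_\La A_x).\]
By Lemma \ref{lem:Nakayama}, an object on which all $H^i$ vanish has zero stalks, and so is zero. By \eqref{eq:reduction} we have $H^i(M(Z))=\prod_xH^i(f^{-1}(x);k)$, so (R1) holds.

\subsection{The blow-up formula}
This is the only place where an orientation is used.

\begin{lemma}\label{lem:blowup}
If $\La$ is complex orientable, then $M$ satisfies {\rm(R2)} and {\rm(R3)}.
\end{lemma}

\begin{proof}
Fix an orientation. It suffices to construct the isomorphisms on $Z$ and push them forward to $X$.

Let $q\colon P\to Z$ be the bundle of lines in a vector bundle of rank $c$, and let $e\in\La^2(P)$ be the Euler class of the tautological line bundle. The powers of $e$ define a map
\[\bigoplus_{r=0}^{c-1}\uL_Z[-2r]\to q_*\uL_P.\]
It is an isomorphism on stalks by \eqref{eq:basis}. This proves (R2).

Now let $b\colon\wt Z\to Z$ be the blow-up along $i\colon C\hookrightarrow Z$, with exceptional divisor $j\colon D\hookrightarrow\wt Z$. The Thom class of the normal bundle of $D$ gives an element $u\in\La^2(\wt Z,\wt Z\setminus D)$. Since $b^*i_*\uL_C\cong j_*\uL_D$, we have
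\[\La^{2r}(\wt Z,\wt Z\setminus D)=\Hom(j_*\uL_D[-2r],\uL_{\wt Z})=\Hom(i_*\uL_C[-2r],b_*\uL_{\wt Z}).\]
So the unit of adjunction and the classes $u,\dots,u^{c-1}$ define a map
\[\uL_Z\oplus\bigoplus_{r=1}^{c-1}i_*\uL_C[-2r]\to b_*\uL_{\wt Z}.\]
Away from $C$ it is an isomorphism because $b$ is. On the stalk at a point $z\in C$, it is given by the restrictions of $1,u,\dots,u^{c-1}$ to $b^{-1}(z)=\PP^{c-1}$. The restriction of $u$ is the Euler class of $\cO(-1)$, so \eqref{eq:basis} applies again. This proves (R3).
\end{proof}

We have now constructed a realization over $X$, and Corollary \ref{cor:cancel} gives the following.

\begin{theorem}\label{thm:sheaf}
Let $\pi\colon Y\to X$ and $\pi'\colon Y'\to X$ be $K$-equivalent over $X$, and let $\La$ be a complex orientable coefficient ring. Then $\pi_*\uL_Y\cong\pi'_*\uL_{Y'}$. In particular there are equivalences of $\La$-modules
\[\La^Y\simeq\La^{Y'}\qquad\text{and}\qquad\La^{\pi^{-1}(x)}\simeq\La^{(\pi')^{-1}(x)}\quad\text{for all } x\in X.\]
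\end{theorem}

\section{Complex cobordism}\label{sec:MU}

\subsection{Removing the completion}
The $p$-completion $\MU_p^\wedge$ is a complex orientable coefficient ring, with homotopy groups $\pi_i\MU\otimes\Z_p$.

\begin{lemma}\label{lem:descent}
Let $B$ and $B'$ have the homotopy type of finite complexes, and let $\La=\MU_p^\wedge$. If $\La^B\simeq\La^{B'}$ as $\La$-modules, then $\MU_{(p)}\wedge B'_+\simeq\MU_{(p)}\wedge B_+$ as $\MU_{(p)}$-modules.
\end{lemma}

\begin{proof}
Taking duals gives an equivalence $\psi\colon\La\wedge B'_+\to\La\wedge B_+$. Homotopy classes of module maps between these two modules form the group
\[[B'_+,\La\wedge B_+]=[B'_+,\MU\wedge B_+]\otimes\Z_p,\]
where the equality holds because $B$ and $B'$ are finite. So there is an element $\phi\in[B'_+,\MU\wedge B_+]$ congruent to $\psi$ modulo $p$. Regard $\phi$ as a map of $\MU_{(p)}$-modules $\MU_{(p)}\wedge B'_+\to\MU_{(p)}\wedge B_+$. After base change to $\F_p$, the maps $\phi$ and $\psi$ induce the same homomorphism $H_\bullet(B';\F_p)\to H_\bullet(B;\F_p)$, which is an isomorphism. By Lemma \ref{lem:Nakayama} the cofiber of $\phi$ is zero.
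\end{proof}

\subsection{Other complex oriented theories}
In the next theorem $E$ is any homotopy commutative ring spectrum with a complex orientation. It need not be connective or highly structured.

\begin{theorem}\label{thm:MU}
Let $Y$ and $Y'$ be $K$-equivalent over $X$.
\begin{enumerate}
\item[(a)] For every prime $p$ we have $\MU_{(p)}\wedge Y_+\simeq\MU_{(p)}\wedge Y'_+$ as $\MU_{(p)}$-modules.
\item[(b)] If $E$ is $p$-local, then $E^\bullet(Y)\cong E^\bullet(Y')$ as graded $E^\bullet(\mathrm{pt})$-modules.
\item[(c)] If every $\pi_iE$ is a finitely generated abelian group, then $E^i(Y)\cong E^i(Y')$ for all $i$. In particular $K^i(Y)\cong K^i(Y')$ and $\MU^i(Y)\cong\MU^i(Y')$.
\end{enumerate}
The same statements hold for the fibers of $Y$ and $Y'$ over any point of $X$.
\end{theorem}

\begin{proof}
Varieties have the homotopy type of finite complexes, so (a) follows from Theorem \ref{thm:sheaf} and Lemma \ref{lem:descent}.

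For (b), the orientation gives a map of homotopy ring spectra $\MU_{(p)}\to E$. A module map $\phi\colon\MU_{(p)}\wedge Y'_+\to\MU_{(p)}\wedge Y_+$ is the same as a map of spectra $Y'_+\to\MU_{(p)}\wedge Y_+$. For $a\in E^i(Y)$, let $\phi^*a\in E^i(Y')$ be the composition
\[Y'_+\xrightarrow{\ \phi\ }\MU_{(p)}\wedge Y_+\xrightarrow{1\wedge a}\MU_{(p)}\wedge\Sigma^iE\longrightarrow\Sigma^iE.\]
The unit and associativity laws, which are needed only up to homotopy, show that $\phi^*$ is $E^\bullet(\mathrm{pt})$-linear and that $\phi\mapsto\phi^*$ respects identities and composition. So an equivalence $\phi$ gives an isomorphism $\phi^*$.

For (c), apply (b) to $E_{(p)}$. We find that the finitely generated abelian groups $E^i(Y)$ and $E^i(Y')$ become isomorphic after localizing at each prime, so they are isomorphic. The proof for the fibers is identical.
\end{proof}

\section{Calabi--Yau flops and orientability}\label{sec:converse}

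\subsection{A sequence of flops}
We use the two small resolutions of a determinantal hypersurface. Fix $d\ge2$, and put $N=2d$ and $\cE=\cO\oplus\cO(-1)$ on $\PP^N$. Let
\[\alpha\colon\cE\to\cO(d)^{\oplus2}\]
be a general homomorphism. Thus $\alpha$ is a $2\times2$ matrix of general forms, of degree $d$ in the first column and $d+1$ in the second. Let $\PP(\cE)$ be the bundle of lines in $\cE$, and define
\begin{align*}
V&=\{(x,\ell)\in\PP(\cE)\mid\alpha(x)\ell=0\},\\
V'&=\{(x,[t])\in\PP^N\times\PP^1\mid t\,\alpha(x)=0\},
\end{align*}
where $t$ is a row vector. Write $h$ and $\tau$ for the hyperplane classes of $\PP^N$ and $\PP^1$, and $\xi$ for the first Chern class of the dual of the tautological line bundle on $\PP(\cE)$.

\begin{lemma}\label{lem:flop}
The varieties $V$ and $V'$ are birational, simply connected Calabi--Yau manifolds of dimension $2d-1$. The pairs $(\PP(\cE),V)$ and $(\PP^N\times\PP^1,V')$ are $(2d-1)$-connected.
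\end{lemma}

\begin{proof}
The rows of $\alpha$ exhibit $V$ as the intersection of two general divisors in the very ample class $\xi+dh$. The columns exhibit $V'$ as the intersection of general divisors in the very ample classes $\tau+dh$ and $\tau+(d+1)h$. The theorems of Bertini and Lefschetz now give smoothness and the connectivity statements.

The canonical classes of $\PP(\cE)$ and $\PP^N\times\PP^1$ are $-2\xi-Nh$ and $-2\tau-(N+1)h$. Since $N=2d$, adjunction shows that $V$ and $V'$ have trivial canonical bundles.

Both varieties map onto the hypersurface $\det\alpha=0$, isomorphically over the open set where $\alpha\ne0$. The locus $\alpha=0$ has dimension $N-4$, so its preimages have dimension $N-3$. As $V$ and $V'$ are irreducible of dimension $N-1$, they are birational.
\end{proof}

The two sides differ in that $V'$ has a nonzero class of degree two pulled back from a sphere, while every such class on $V$ is detected on a large projective space.

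\begin{lemma}\label{lem:detect}
Let $k$ be a field. For every nonzero $v\in H^2(V;k)$ there is a continuous map $g\colon\PP^{d-1}\to V$ with $g^*v\ne0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:flop}, $v$ is the restriction of a nonzero class $ah+b\xi$ on $\PP(\cE)$. The summands $\cO$ and $\cO(-1)$ give two sections $\PP^N\to\PP(\cE)$, which pull this class back to $ah$ and $(a+b)h$. One of these is nonzero. Restrict the corresponding section to a linear subspace $\PP^{d-1}$. Since $\PP^{d-1}$ is a complex of dimension $2d-2$ and $(\PP(\cE),V)$ is $(2d-1)$-connected, the restriction is homotopic to a map $g$ with image in $V$.
\end{proof}

\subsection{The converse}

\begin{theorem}\label{thm:converse}
Let $\La$ be a coefficient ring. If $\La^V\simeq\La^{V'}$ as $\La$-modules for infinitely many $d$, then $\La$ is complex orientable.
\end{theorem}

\begin{proof}
For a finite complex $B$, the reduction map $\La^2(B)\to H^2(B;k)$ is the natural map $\pi_{-2}P\to\pi_{-2}(k\otimes_\La P)$ for $P=\La^B$. So whether it is zero depends only on the $\La$-module $\La^B$.

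For $B=V'$ it is nonzero. Indeed, the pullback of $1\in\pi_0\La=\wt\La^2(\PP^1)$ reduces to $\tau$, which is nonzero on $V'$ by Lemma \ref{lem:flop}. If $\La^V\simeq\La^{V'}$, there is therefore a class $w\in\La^2(V)$ with nonzero reduction. By Lemma \ref{lem:detect}, some pullback $e=g^*w\in\La^2(\PP^{d-1})$ has nonzero reduction as well. The class $e$ is reduced, because $\pi_{-2}\La=0$. Its restriction to $\PP^1$ is an element of the local ring $\pi_0\La$ with nonzero image in $k$, hence a unit.

By \eqref{eq:basis}, the powers of $e$ span $\La^\bullet(\PP^n)$ for every $n\le d-1$. So the restriction map $\wt\La^2(\PP^{n+1})\to\wt\La^2(\PP^n)$ is surjective for $n<d-1$, and hence for all $n$, since $d$ is arbitrarily large. We can now lift $1\in\wt\La^2(\PP^1)$ step by step to an element of $\varprojlim\wt\La^2(\PP^n)$. By the Milnor exact sequence it comes from $\wt\La^2(\PP^\infty)$.
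\end{proof}

This completes the proof of the second theorem of the introduction: (a) implies (b) by Theorem \ref{thm:sheaf}, (b) implies (c) by Example \ref{ex:K}, and (c) implies (a) by Theorem \ref{thm:converse}.

\begin{remark}
One can see directly that the Steenrod operations of $V$ and $V'$ differ. On $\PP(\cE)$ we have $\xi^2=\xi h$, so $(ah+b\xi)^p=ah^p+b\xi h^{p-1}$ in mod $p$ cohomology. For $d>p$ it follows that the $p$th power operation is injective on $H^2(V;\F_p)$, while on $V'$ it kills $\tau$.
\end{remark}

\section{Algebraic correspondences}\label{sec:cycles}

In this section $X$ is a point, and $Y$, $Y'$ are $K$-equivalent smooth complete varieties of dimension $n$. Let $U$ be a nonempty open set on which the birational map between them is an isomorphism. We view $U$ as a subset of both varieties, and let $\Gamma\subset Y\times Y'$ be the closure of its diagonal.

\begin{theorem}\label{thm:correspondence}
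For every finite set $S$ of primes there is an $n$-cycle $T$ with integer coefficients, supported on $(Y\setminus U)\times(Y'\setminus U)$, such that for all $p\in S$ the map
\[(\Gamma+T)_*\colon H^\bullet(Y;\Z_p)\to H^\bullet(Y';\Z_p)\]
is an isomorphism. Its inverse is induced by an algebraic cycle with coefficients in $\Z_p$.
\end{theorem}

\subsection{Cycles relative to $U$}
Fix $p$. A \emph{marked variety} is a smooth connected complete variety $Z$, of one of two kinds. One of the first kind comes with an open embedding $U\subset Z$, and we put $\partial Z=Z\setminus U$. One of the second kind has no extra structure, and we put $\partial Z=Z$. In either case, collapsing $\partial Z$ gives a map of sets $Z\to U\sqcup\{\infty\}$. Let $R(Z,Z')\subset Z\times Z'$ be the fiber product of two such maps. It is the union of $\partial Z\times\partial Z'$ and, when both varieties are of the first kind, the closure of the diagonal of $U$. In particular it is Zariski closed.

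Consider the pairs $(Z,r)$ with $Z$ marked and $r\in\Z$, and put
\[H^i(Z,r)=H^{i-2r}(Z;\Z_p),\qquad (Z,r)\tw1=(Z,r+1).\]
A morphism $(Z,r)\to(Z',r')$ is a graded homomorphism $H^\bullet(Z,r)\to H^\bullet(Z',r')$ which is induced by a $\Z_p$-linear combination of subvarieties of $R(Z,Z')$ of dimension $\dim Z'+r'-r$.

The composition of two correspondences is represented by a cycle on the set-theoretic composition of their supports, and it induces the composition of the maps on cohomology \cite[\S\S8.1, 16.1, 19.2]{Fu}. Since the sets $R(Z,Z')$ are fiber products over a common base, we obtain a category. Let $\cC_U$ be the result of adjoining finite direct sums and images of idempotents. The functor $H^\bullet$ is faithful on $\cC_U$, so the Hom modules are finitely generated.

\begin{lemma}\label{lem:invertible}
An endomorphism $\phi$ in $\cC_U$ is invertible if $H^\bullet(\phi)$ is.
\end{lemma}

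\begin{proof}
The inverse of $H^\bullet(\phi)$ is an endomorphism of a finitely generated $\Z_p$-module, so it satisfies a monic polynomial over $\Z_p$. It is therefore a polynomial in $H^\bullet(\phi)$.
\end{proof}

\begin{lemma}\label{lem:cycle blowup}
Let $Z$ be a marked variety, and let $b\colon\wt Z\to Z$ be the blow-up along a smooth connected closed subvariety $C\subset\partial Z$ of codimension $c\ge1$. Mark $\wt Z$ in the same way as $Z$, and take $C$ to be of the second kind. Then
\[(\wt Z,0)\cong(Z,0)\oplus\bigoplus_{r=1}^{c-1}(C,r)\]
in $\cC_U$. Likewise {\rm(R2)} holds for varieties of the second kind.
\end{lemma}

\begin{proof}
Let $j\colon D\to\wt Z$ be the exceptional divisor, $q\colon D\to C$ the projection, and $e$ the first Chern class of the normal bundle of $D$. Define a morphism $\Phi$ from the right side to the left by $b^*$ on $(Z,0)$ and $j_*e^{r-1}q^*$ on $(C,r)$. Define $\Psi$ in the other direction, with components $b_*$ in $(Z,0)$ and $q_*e^{c-s-1}j^*$ in $(C,s)$. These are morphisms of $\cC_U$, since they are given by the graph of $b$ and by cycles on $D\subset C\times\partial\wt Z$.

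The map $H^\bullet(\Phi)$ is an isomorphism by the blow-up formula for ordinary cohomology. We have $b_*b^*=1$ and $j^*j_*=e$. Also $q_*(e^m)$ is $0$ for $m<c-1$ and $\pm1$ for $m=c-1$. It follows that $\Psi\Phi$ has no components between $(Z,0)$ and the other summands, and that its component from $(C,r)$ to $(C,s)$ is multiplication by $q_*(e^{c-1+r-s})$. So $\Psi\Phi$ is triangular with diagonal entries $\pm1$, and $H^\bullet(\Psi)$ is an isomorphism too. By Lemma \ref{lem:invertible}, both $\Psi\Phi$ and $\Phi\Psi$ are invertible in $\cC_U$, and hence so is $\Phi$.

For a projective bundle $q\colon P\to Z$, let $e$ be the first Chern class of the tautological line bundle. The same argument applies to the maps $e^rq^*$ and $q_*e^{c-s-1}$ for $0\le r,s\le c-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:correspondence}}
For connected $Z$, put $M(Z)=(Z,0)$, where $Z$ is taken to be of the second kind, and extend $M$ additively. By Lemma \ref{lem:cycle blowup} this is a realization over a point, so we have a homomorphism $\chi\colon\cM_{\mathrm{pt}}\to K(\cC_U)$.

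Now regard $Y$ and $Y'$ as marked varieties of the first kind. By the weak factorization theorem \cite[Theorem 0.1.1]{AKMW}, they are joined by a chain of blow-ups and blow-downs of smooth complete varieties, along smooth connected centers disjoint from $U$. For each blow-up $\wt Z\to Z$ in the chain, Lemma \ref{lem:cycle blowup} gives
\[[(\wt Z,0)]-[(Z,0)]=\sum_{r=1}^{c-1}\chi(\LL^r[C])=\chi([\wt Z]-[Z]).\]
Summing along the chain and applying Theorem \ref{thm:Kontsevich}, we get
\[[(Y,0)]-[(Y',0)]=\chi([Y]-[Y'])\in\chi(F^1).\]
Hence $(Y,0)\cong(Y',0)$ in $\cC_U$ by Proposition \ref{prop:cancel}.

Such an isomorphism is induced by a cycle $a\Gamma+T_p$, where $a\in\Z_p$ and $T_p$ is a $\Z_p$-linear combination of $n$-dimensional subvarieties of $\partial Y\times\partial Y'$. On $H^0$ the cycle $\Gamma$ acts as the identity, and $T_p$ acts as zero because $\dim\partial Y'<n$. So $a$ is a unit, and after rescaling we may take $a=1$.

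Only finitely many subvarieties occur in the cycles $T_p$ for $p\in S$. By the Chinese remainder theorem there is an integer combination $T$ of them with $T\equiv T_p$ modulo $p$ for all $p\in S$. Then
\[(\Gamma+T)_*=(\Gamma+T_p)_*\circ(1+p\phi)\]
for some endomorphism $\phi$ of $(Y,0)$. The factor $1+p\phi$ is invertible in $\cC_U$ by Lemma \ref{lem:invertible}, and the theorem follows. \qed

\subsection{Integral Hodge classes}
Let $\Hdg^j(Y)\subset H^{2j}(Y;\Z)$ be the group of classes whose image in complex cohomology has type $(j,j)$, and let $\Alg^j(Y)\subset\Hdg^j(Y)$ be the subgroup of classes of algebraic cycles.

\begin{corollary}
If $Y$ and $Y'$ are $K$-equivalent smooth projective varieties, then for every $j$ we have
\[\Hdg^j(Y)/\Alg^j(Y)\cong\Hdg^j(Y')/\Alg^j(Y').\]
In particular the Hodge conjecture in codimension $j$, with rational or with integer coefficients, holds for $Y$ if and only if it holds for $Y'$.
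\end{corollary}

\begin{proof}
Morphisms in $\cC_U$ between $(Y,0)$ and $(Y',0)$ preserve the submodules $\Hdg^j\otimes\Z_p$ and $\Alg^j\otimes\Z_p$. By Theorem \ref{thm:correspondence}, the two finitely generated groups become isomorphic after tensoring with $\Z_p$ for each $p$. So they are isomorphic.
\end{proof}

\section{Technical proofs}\label{sec:technical}

\subsection{Semialgebraic partitions}
Every complex variety is semialgebraically homeomorphic to a semialgebraic subset of a real affine space \cite{Ro}. We use the following consequences of the triangulation theorem and Hardt's triviality theorem \cite[9.2.1 and 9.3.2]{BCR}. First, every semialgebraic set has the homotopy type of a finite complex. Second, for any morphism of varieties $f\colon Z\to X$, there is a semialgebraic homeomorphism of $X$ with a union of open simplices of a finite simplicial complex, such that over each of these simplices $\sigma$ the map $f$ is homeomorphic to a projection $\sigma\times F_\sigma\to\sigma$.

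For a locally closed subset $B\subset X$, let $\uL_{B,X}$ denote the extension by zero of the constant sheaf on $B$.

\begin{lemma}\label{lem:generation}
If $f\colon Z\to X$ is proper, then $f_*\uL_Z$ lies in the thick subcategory of $D(X,\La)$ generated by the sheaves $\uL_{O,X}$ with $O\subset X$ open and semialgebraic.
\end{lemma}

\begin{proof}
Choose simplices $\sigma_1,\dots,\sigma_m$ as above, listed in order of decreasing dimension. Then each $O_j=\sigma_1\cup\dots\cup\sigma_j$ is open and semialgebraic. Put $O_0=\emptyset$. The triangles
\[\uL_{O_{j-1},X}\to\uL_{O_j,X}\to\uL_{\sigma_j,X}\xrightarrow{[1]}\]
show that each $\uL_{\sigma_j,X}$ lies in the thick subcategory.

The filtration of $X$ by the sets $O_j$ expresses $f_*\uL_Z$ as an iterated extension of its restrictions to the simplices $\sigma_j$, extended by zero. By proper base change, the restriction to $\sigma_j$ is the constant sheaf with value $\La^{F_{\sigma_j}}$. This module is perfect, so the extension by zero lies in the thick subcategory generated by $\uL_{\sigma_j,X}$.
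\end{proof}

\subsection{Proof of Proposition \ref{prop:finite}}
Let $f\colon Z\to X$ and $g\colon Z'\to X$ be in $\Sm(X)$. It is enough to show that the $\La$-module $\RHom(f_*\uL_Z,g_*\uL_{Z'})$ is perfect, since its homotopy groups are then finitely generated over $\Z_p$.

The sheaves $A$ for which $\RHom(A,g_*\uL_{Z'})$ is perfect form a thick subcategory. For an open semialgebraic set $O\subset X$ we have
\[\RHom(\uL_{O,X},g_*\uL_{Z'})\simeq\La^{g^{-1}(O)},\]
and this is perfect because $g^{-1}(O)$ is semialgebraic. By Lemma \ref{lem:generation}, the subcategory contains $f_*\uL_Z$. \qed

\end{document}
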